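\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypo}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}

\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\Aff{\mathbb{A}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\gothm{\mathfrak{m}}
\def\gotho{\mathfrak{o}}
\def\gothp{\mathfrak{p}}
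\def\gothq{\mathfrak{q}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Weakly admissible implies admissible\\ in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
By a theorem of Colmez and Fontaine, a weakly admissible filtered isocrystal
comes from a $p$-adic Galois representation. The analogue for families is false,
as Faltings and Hartl showed using period domains. We prove that it is true for
families over a curve whose period map has Zariski dense image: such a family
comes from a crystalline $\QQ_p$-local system if and only if it is weakly
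admissible at every classical point. This applies to filtered $F$-isocrystals on
curves with full linear or symplectic monodromy, with no restriction on the
prime, rank, slopes, weights or ramification. The statement fails without the
density hypothesis, and it fails over surfaces. The main tool is a positivity
theorem on the Fargues--Fontaine curve for those derivations of crystalline
periods which respect all rigid analytic relations.
\end{abstract}

\section*{Introduction}

This paper extends the Colmez--Fontaine theorem from a point to a curve
(Theorems~\ref{T:main} and~\ref{T:isoc}). We deduce the extension from an
inequality, valid over a base of any dimension, which constrains the points where
weak admissibility fails to imply admissibility (Theorem~\ref{T:inequality}).

\subsection{Context}

Colmez and Fontaine \cite{cf} proved that a filtered isocrystal over a $p$-adic
field comes from a crystalline representation if and only if it satisfies a
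numerical condition, weak admissibility. Berger \cite{berger} derived this from
Kedlaya's slope filtration theorem. A filtered isocrystal defines a Frobenius
module over the Robba ring. If that module is not pure, then the first step of
its slope filtration comes from a subisocrystal, which violates the numerical
condition.

In \cite{kedlaya-relative}, Kedlaya generalized the slope filtration theorem with
a view to $p$-adic Hodge theory in families, naming the conjecture of Rapoport
and Zink on period domains \cite{rz} as one target. The work of Hartl
\cite{hartl-rz} and Kedlaya--Liu \cite{kl} has since provided a criterion: a
family of filtered isocrystals comes from a $\QQ_p$-local system exactly when the
Frobenius module is pure of slope $0$ at every Berkovich point of the base. This
criterion is not numerical. The residue field of a Berkovich point may be
perfectoid, even on a curve, and a destabilizing submodule then need not come
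from a subisocrystal.

The difficulty is real. Faltings \cite{faltings-cover} and Hartl \cite{hartl-rz}
found weakly admissible points of Grassmannians which are not admissible. By
Chen--Fargues--Shen \cite{cfs} and Chen \cite{chen}, the two notions agree on a
whole period domain only under restrictive group-theoretic conditions. In equal
characteristic, Hartl \cite{hartl-equal} proved that they agree over certain
nondiscretely valued fields, but his condition excludes perfectoid fields. For
filtered $F$-isocrystals, Brinon \cite{brinon} proposed a notion of weak
admissibility which tests subobjects over the whole base, and showed that it
suffices in rank $1$; Moon \cite{moon} showed that it does not suffice in
general. Relative Fontaine--Laffaille theory \cite{faltings-crys} does produce
local systems, but it starts from an integral structure and requires small
weights.

\subsection{About the results}

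Let $K$ be a complete discretely valued field of mixed characteristic with
algebraically closed residue field. Let $D$ be an isocrystal of rank $n$, and let
$\pi$ be a map from a smooth rigid space $S$ over $K$ to a flag variety of $D$,
satisfying Griffiths transversality. Our main theorem says that if $S$ is a
connected curve, $\pi$ has Zariski dense image, and the Newton polygon lies on or
above the Hodge polygon with the same endpoints, then \emph{every nonclassical
point of $S$ is admissible}. Thus the only obstructions to the existence of a
local system are Fontaine's inequalities at the classical points. The same holds
in the presence of a symplectic form, and the resulting criterion extends to
filtered $F$-isocrystals on a smooth formal curve. We do not treat other
structure groups. The local systems we obtain have lattices locally, but in
general not globally.

In any dimension, let $d(x)$ be the least dimension of a $K$-analytic subspace
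through a point $x$, let $c(x)$ be the codimension of the algebraic Zariski
closure of $\pi(x)$, and let $w$ be the difference between the extreme weights.
We prove that a weakly admissible point which is not admissible satisfies
\[
d(x) + w\, c(x) \geq 2.
\]
For isoclinic $D$ and the group $\GL(D)$, the right side can be replaced by $n$.

The proof differentiates the coordinates of the destabilizing subbundle. These
generate a Frobenius-stable field of crystalline periods. Consider the
derivations of that field which extend, at every point of the Fargues--Fontaine
curve, to derivations of $B_{\mathrm{dR}}^+$ obeying the chain rule for analytic
functions. We show that there is a vector bundle of such derivations which has
positive slopes and whose rank is the full transcendence degree
(Theorem~\ref{T:positive}). On the other hand, deformations of a destabilizing
subbundle are governed by a bundle with negative slopes. Comparing degrees gives
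the inequality.

Several of the ideas are borrowed. The use of derivations to prove transcendence
inequalities goes back to Ax \cite{ax}. The arguments showing that a positive
bundle of vector fields is integrable, and has algebraic leaves, are modeled on
those of Miyaoka \cite{miyaoka}, Bogomolov--McQuillan \cite{bm} and Bost
\cite{bost}. The description of deformations over the curve by slopes of a
tangent bundle underlies the Jacobian criterion of Fargues--Scholze \cite{fs}.
For transcendence and intersection problems about $p$-adic periods in a related
spirit, see Howe--Klevdal \cite{hk} and Howe--Li \cite{hl}.

\subsection{Structure of the paper}

We state the main assertions first and defer the technical arguments; each of the
last two sections begins with an overview.

In Section~\ref{sec:statement}, we state the inequality, deduce the admissibility
theorems from it, and give the two counterexamples.

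In Section~\ref{sec:der}, we prove the positivity theorem for derivations. This
section does not involve filtered isocrystals.

In Section~\ref{sec:bound}, we deduce the inequality from the positivity theorem.

\section{Statement of the admissibility theorem}
\label{sec:statement}

\subsection{Vector bundles and slopes}

\begin{hypo}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$,
$K_0 = W(k)[1/p]$, and $K$ is a finite extension of $K_0$. Isocrystals are
finite-dimensional over $K_0$. A \emph{point} of a rigid space over $K$ is a
Berkovich point; it is \emph{classical} if its residue field is finite over $K$.
\end{hypo}

We recall some standard material from \cite{ff}; see also \cite[Chapter~II]{fs}.

\begin{defn}
Let $F \supset k$ be an algebraically closed field, complete for a nontrivial
absolute value which is trivial on $k$. For a compact interval
$I \subset (0,\infty)$, let $B_I = B_{F,I}$ be the extended Robba ring, that is,
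the completion of $W(\gotho_F)[1/p, 1/[\varpi]]$ for the Gauss norms indexed by
$I$; here $\varpi$ is a pseudouniformizer. This ring is a principal ideal domain.
Each maximal ideal is generated by a primitive element of degree $1$, which still
generates a maximal ideal after $F$ is enlarged. Put
\[
B = \varprojlim_I B_I, \qquad M = \Frac B.
\]
These carry a Frobenius $\phi$, and $M^{\phi=1}$ is the function field of the
Fargues--Fontaine curve $X = X_F$.

Fix $I$ large enough to contain a fundamental domain for $\phi$, and represent
each closed point $y$ of $X$ by a maximal ideal of $B_I$. The completed local
ring $\cO_y$ is a discrete valuation ring whose residue field is a complete
algebraically closed extension of $K_0$. We have $M \subset \Frac \cO_y$.
\end{defn}

\begin{notation}
For a vector bundle $\cV$ on $X$, write $\cV_y$ for its completed stalk at $y$,
and $\cV_M$ for the extension of its generic fibre to $M$. Subbundles (saturated
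subsheaves) of $\cV$ correspond to $\phi$-stable subspaces of $\cV_M$. A
$\phi$-equivariant map $\cV_M \to \cW_M$ is a map of bundles if and only if it
carries each $\cV_y$ into $\cW_y$.

An isocrystal $D$ defines a bundle $\cE(D)$ with $\cE(D)_M = D \otimes M$ and
$\cE(D)_y = D \otimes \cO_y$. Its slopes are the negatives of the slopes of $D$.
Our signs are those usual for vector bundles, and so are opposite to those of
\cite{kedlaya-relative}.
\end{notation}

\begin{remark} \label{R:slopes}
Call a bundle \emph{positive}, \emph{nonnegative} or \emph{negative} if all of
its Harder--Narasimhan slopes are so. Write $\cV^+$ for the largest positive
subsheaf of $\cV$; it is a step of the Harder--Narasimhan filtration. We use the
following consequences of the classification of bundles on $X$.
\begin{itemize}
\item Positivity is preserved by extensions, by quotients, by enlarging a bundle
within its generic fibre, and by tensoring with a nonnegative bundle.
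\item A subsheaf of a nonnegative bundle $\cV$ has degree at most $\deg \cV$. The
inequality is strict for a proper subsheaf of a positive bundle.
\item A nonzero subsheaf of a negative bundle has degree at most $-1$.
\item Nonnegative bundles are globally generated. We have
$H^0(\cO_X) = \QQ_p$ and $H^1(\cO_X) = 0$.
\item Slopes are unchanged when $F$ is enlarged.
\end{itemize}
\end{remark}

\subsection{Families of filtered isocrystals}
\label{subsec:families}

\begin{defn} \label{D:family}
Let $D$ be an isocrystal of rank $n$. We treat two cases together.
\begin{itemize}
\item In the \emph{linear case}, $G = \GL(D)$, and $\Fl$ is the variety over $K$
of decreasing filtrations of $D$ of a fixed type.
\item In the \emph{symplectic case}, $D$ has a perfect alternating pairing with
$\langle \phi a, \phi b \rangle = p^m \phi\langle a,b \rangle$ for some integer
$m$. Then $G = \Sp(D)$, and $\Fl$ is the variety of filtrations of a fixed type
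with $(\Fil^i)^\perp = \Fil^{m+1-i}$.
\end{itemize}
The \emph{weights} are the jumps of the filtration, and $w$ is the largest weight
minus the smallest. A \emph{family} over a smooth rigid space $S/K$ is a map
$\pi: S \to \Fl^{\mathrm{an}}$ such that the induced filtration of
$D \otimes \cO_S$ satisfies $d(\Fil^i) \subseteq \Fil^{i-1} \otimes \Omega_S$.
It has \emph{dense periods} if $\pi(S)$ lies in no proper closed algebraic
subvariety of $\Fl$.
\end{defn}

\begin{defn}
For a subisocrystal $D'$ of $D$, let $t_N(D')$ be the sum of its slopes, and let
$t_H(D',x)$ be the sum of the weights of the filtration induced on it at
$x \in S$. The point $x$ is \emph{weakly admissible} if
$t_H(D',x) \leq t_N(D')$ for all $D'$, with equality for $D' = D$. This implies
\emph{Mazur's inequality}: the Newton polygon of $D$ lies on or above the Hodge
polygon, with the same endpoints.
\end{defn}

\begin{defn}
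Let $x \in S$, and let $C$ be a complete algebraically closed extension of its
residue field. Take $F = C^\flat$. Then $X$ has a point $\infty$ with
$\cO_\infty = B_{\mathrm{dR}}^+(C)$, cut out by Fontaine's element
$t \in B^{\phi=p}$. Lift $x$ to a $K$-linear point $\tilde{x}$ with values in
$\cO_\infty$, and put
\[
\Xi_x = \sum_i t^{-i} \Fil^i_{\tilde{x}} \subset D \otimes \Frac \cO_\infty.
\]
By Taylor's formula and transversality, this lattice does not depend on the lift.
Let $\cE_x$ be the bundle which agrees with $\cE(D)$ away from $\infty$ and has
completed stalk $\Xi_x$ there. Its degree is $t_H(D,x) - t_N(D)$. The point $x$
is \emph{admissible} if $\cE_x$ is trivial.
\end{defn}

\begin{remark} \label{R:local system}
A classical point is admissible if and only if it is weakly admissible \cite{cf}.
The lattices $\Xi_x$ are the fibres of a $\mathbb{B}_{\mathrm{dR}}^+$-local
system \cite[\S 7]{scholze}, so the $\cE_x$ are the fibres of a bundle on the
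relative curve. By Kedlaya--Liu \cite{kl} (see also
\cite[Theorem~II.2.19, Corollary~II.2.20]{fs}), this bundle comes from a
$\QQ_p$-local system on $S$ if and only if every point is admissible. In that
case we say that the family \emph{comes from a crystalline local system}. The
stalks at classical points are then the representations given by \cite{cf}.
\end{remark}

\subsection{The admissibility theorem}

\begin{theorem}[Admissibility theorem] \label{T:main}
Consider a family with dense periods over a smooth connected rigid curve $S/K$.
If Mazur's inequality holds, then every nonclassical point of $S$ is admissible.
Consequently, the family comes from a crystalline local system if and only if it
is weakly admissible at every classical point.
\end{theorem}

This is a special case of a statement in arbitrary dimension.

\begin{notation} \label{N:dc}
Let $0 = D^0 \subset D^1 \subset \cdots \subset D^l = D$ be the filtration whose
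successive quotients are isoclinic of strictly increasing slopes. For $x \in S$,
let $c(x)$ be the codimension in $\Fl$ of the Zariski closure of $\pi(x)$. Let
$d(x)$ be the minimum of $\dim \cO(U)/\gothq_x$ over affinoid subdomains $U$
containing $x$, where $\gothq_x$ is the ideal of functions vanishing at $x$.
\end{notation}

\begin{theorem} \label{T:inequality}
Consider a family over a smooth rigid space $S/K$. Let $x$ be a point such that
$t_H(D^i,x) \leq t_N(D^i)$ for all $i$, with equality for $i = l$. If $x$ is not
admissible, then
\[
d(x) + w\,c(x) \geq 2.
\]
In the linear case with $D$ isoclinic, we have $d(x) + w\,c(x) \geq n$.
\end{theorem}
\begin{proof}
See Subsection~\ref{subsec:bound overview}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $x$ be nonclassical. The inverse image of a proper closed subvariety of $\Fl$
is a proper analytic subset of $S$, and so consists of classical points. Hence
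$c(x) = 0$. In particular, the filtration at $x$ is in general position with
respect to the $D^i$, so $t_H(D^i,x)$ is the sum of the $\dim D^i$ smallest
weights. Mazur's inequality therefore gives the hypothesis of
Theorem~\ref{T:inequality}. Since $d(x) \leq 1$, the point $x$ is admissible. The
last assertion follows from Remark~\ref{R:local system}.
\end{proof}

\begin{remark}
In the linear case with weights $0$ and $1$, the admissible locus in $\Fl$ is the
image of the \'etale period morphism from a Rapoport--Zink space
\cite{faltings-cover, hartl-rz}. Thus every Zariski dense smooth connected curve
over $K$ in the weakly admissible locus lifts, \'etale locally, to the moduli
space of $p$-divisible groups. One cannot expect a global $\ZZ_p$-lattice: the
Gross--Hopkins local system on $\mathbb{P}^1$ \cite{gh} has none.
\end{remark}

\subsection{Filtered $F$-isocrystals}

\begin{defn}
Let $\mathfrak{S}$ be a smooth connected formal curve over $\gotho_K$, with
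generic fibre $S$. A \emph{filtered $F$-isocrystal} is a convergent
$F$-isocrystal $\cD$ on the special fibre, together with a Griffiths transversal
filtration by subbundles of the associated connection on $S$. In the symplectic
case, we are also given a pairing as in Definition~\ref{D:family}.

Evaluating $\cD$ on $A_{\mathrm{cris}}$ and modifying at $\infty$ again gives a
bundle on the relative curve over $S$. Its fibres are all trivial exactly when
the filtered $F$-isocrystal is associated with a crystalline $\QQ_p$-local
system. We need only two properties of this construction. First, it commutes with
extension of $K$. Second, on the residue disc of a closed point $z$, the
$F$-isocrystal is canonically constant with fibre $\cD_z$, and one recovers a
family as in Subsection~\ref{subsec:families}. We say that $\cD$ has \emph{dense
periods} if this family does.
\end{defn}

\begin{remark} \label{R:dense}
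This condition is independent of $z$ and invariant under extension of $K$. To see
this, let $\mathcal{L} \subset \bigotimes_i \wedge^{\rank \Fil^i} \cD$ be the
Pl\"ucker line of the filtration. By the Wronskian criterion, the Hilbert function
of the Zariski closure of the period image, evaluated at $m$, is the rank of the
connection generated by $\mathcal{L}^{\otimes m}$. That rank is a generic rank on
$S$.

This also shows that $\cD$ has dense periods whenever its differential Galois
group contains $\mathrm{SL}_n$ (in the linear case) or $\Sp_n$ (in the symplectic
case). The group may be computed over any differential subfield of the
meromorphic functions over which the connection and filtration are defined; for
instance, over the function field, if they are algebraic.
\end{remark}

\begin{theorem} \label{T:isoc}
A filtered $F$-isocrystal with dense periods on a smooth connected formal curve
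over $\gotho_K$ is associated with a crystalline $\QQ_p$-local system if and only
if it is weakly admissible at every classical point.
\end{theorem}
\begin{proof}
Necessity is clear. Conversely, Theorem~\ref{T:main} shows that every point of
every residue disc is admissible. There remains the point $\eta$ which
specializes to the generic point of the special fibre. The Newton polygon of
$\cD$ is constant on a dense open subset \cite{katz, kedlaya-notes}, so Mazur's
inequality holds at the generic point.

Extend $k$ to an algebraic closure of the function field of the special fibre,
and extend $K$ accordingly. The generic point gives rise to a closed point, whose
entire residue disc maps to $\eta$. By Remark~\ref{R:dense} and
Theorem~\ref{T:main}, the nonclassical points of that disc are admissible. Hence
so is $\eta$.
\end{proof}

\subsection{Two counterexamples}

\begin{example}[Density is needed] \label{E:line}
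Choose isocrystals $D_1$ and $D_2$ with $\cE(D_1) = \cO(1/2)$ and
$\cE(D_2) = \cO(1/3)$. Let $C$ be the completed algebraic closure of $K$. For
$a \in D_1 \otimes C$, filter $D_1 \oplus K_0$ with weights $-1,-1,0$ by letting
$\Fil^0$ be spanned by $(a,1)$. The resulting bundle $\cV_a$ is an extension of
$\cO_X$ by $\cO(-1/2)$. It has a nonzero section if and only if $a$ lies in the
image of the evaluation map
\[
\theta: H^0(\cO(1/2)) \to D_1 \otimes C.
\]
Otherwise $\cV_a$ is negative of degree $-1$, so $\cV_a \cong \cO(-1/3)$.

The map $\theta$ is injective and Galois equivariant. If $\theta(u)$ is defined
over a finite extension $K'$ of $K$, then $u$ is fixed by the Galois group of
$K'$, whose invariants in $B$ are $K_0$. Thus $u \in D_1^{\phi=1} = 0$.

Now fix a nonzero linear form $\lambda: D_1 \to K_0$, and let $S$ be the affine
line $\lambda(a) = 1$. We have just seen that no classical point of $S$ lies in
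the image of $\theta$. However, $\lambda\theta$ is surjective: the sections of
$\cO(1/2)$ killed by $\lambda$ at $\infty$ form a subsheaf of degree $0$, which
must be $\cO_X^2$, and $H^1(\cO_X) = 0$. So some $C$-point of $S$ does lie in the
image.

Put $D = (D_1 \oplus K_0) \otimes D_2$, giving $D_2$ the trivial filtration. This
is a family of rank $9$ over $S$, with $w=1$ and
$\cE_a = \cV_a \otimes \cO(1/3)$. It is admissible at every classical point, but
not at every point.
\end{example}

\begin{example}[Dimension $1$ is needed] \label{E:surface}
In Example~\ref{E:line}, the whole line lies in the weakly admissible locus of
$\Fl$, since each subisocrystal imposes a Zariski open condition which holds at
all classical points of the line. The weakly admissible locus is open
\cite{rz, hartl-rz}. Choose a closed disc $\Delta \subset S$ containing a
nonadmissible point, and a standard chart $\Aff^{18} \subset \Fl$ containing $S$.
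Let $g(s)$ be a tuple of $18$ algebraically independent convergent power series
over $K$ with $g(0) = 0$. On the product of $\Delta$ with a small enough disc,
the map $(a,s) \mapsto a + g(s)$ defines a family with dense periods. It is
weakly admissible everywhere, but it has a nonadmissible point.
\end{example}

\section{Derivations of period fields}
\label{sec:der}

In this section $F$ is arbitrary. Only the definitions in
Subsection~\ref{subsec:der overview} and Theorem~\ref{T:positive} are used in
Section~\ref{sec:bound}.

\subsection{Overview}
\label{subsec:der overview}

\begin{defn}
Let $y$ be a closed point of $X$. Write $\gothm$ for the maximal ideal of $\cO_y$
and $\theta$ for reduction modulo $\gothm$. Each $\cO_y/\gothm^j$ is a Banach
$K_0$-algebra, in which the elements $a$ with $|\theta(a)| \leq 1$ are
power-bounded. For a tuple $a$ of such elements of $\cO_y$ and a series $g$ in the
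Tate algebra $K_0\langle Z_1, \dots, Z_r \rangle$, we may thus form
$g(a) \in \cO_y$. A $K_0$-derivation $\partial$ of $\cO_y$ is \emph{analytic} if
\[
\partial(g(a)) = \sum_i \frac{\partial g}{\partial Z_i}(a)\, \partial a_i
\]
for all such $g$ and $a$. The analytic derivations form an $\cO_y$-module closed
under brackets. We extend them to $\Frac \cO_y$.
\end{defn}

\begin{defn} \label{D:period field}
A \emph{period field} is a subfield $L$ of $M$ which is the field of definition
over $K_0$ of a $\phi$-stable subspace of $D \otimes M$, for some isocrystal $D$.
Period fields are finitely generated over $K_0$ and satisfy $\phi(L) = L$. A
compositum of two period fields is a period field. Write $\Der(L)$ for the
$M$-vector space of $K_0$-derivations $L \to M$, on which $\phi$ acts by
conjugation. Let
\[
T_y(L) \subset \Der(L) \otimes_M \Frac \cO_y
\]
be the $\cO_y$-module of restrictions to $L$ of analytic derivations of $\cO_y$.

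By taking an exterior power and twisting, we can always present $L$ by means of a
nowhere vanishing section $\bv \in H^0(\cE(D))$. If $\bv$ has coordinates
$v_0, \dots, v_n$ with $v_0 \neq 0$, then $L = K_0(f_1, \dots, f_n)$ for
$f_i = v_i/v_0$. Put $\cH = \cE(D)/\cO_X \bv$. The map
\[
\Der(L) \to \cH_M, \qquad
\partial \mapsto v_0\,(0, \partial f_1, \dots, \partial f_n) \bmod \bv
\]
is injective, $\phi$-equivariant and independent of the coordinates. It carries
$T_y(L)$ into $\cH_y$, as one sees by taking $v_0$ to be a unit at $y$.
\end{defn}

\begin{defn}
Let $\Theta(L)$ be the largest positive subsheaf of $\cH$ such that
$\Theta(L)_y \subseteq T_y(L)$ for all $y$. It exists because both conditions are
preserved by sums. Any $\phi$-equivariant map $\cV_M \to \Der(L)$, with $\cV$
positive, which carries each $\cV_y$ into $T_y(L)$ factors through $\Theta(L)$.
Hence $\Theta(L)$ is independent of the presentation, and an inclusion
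$L \subseteq L'$ induces a restriction map $\Theta(L') \to \Theta(L)$.
\end{defn}

\begin{theorem}[Positivity theorem] \label{T:positive}
For every period field $L$, we have $\Theta(L)_M = \Der(L)$.
\end{theorem}

The theorem rests on the following three statements.

\begin{prop} \label{P:nonzero}
If $L \neq K_0$ is a period field, then $\Theta(L) \neq 0$.
\end{prop}
\begin{proof}
See Subsection~\ref{subsec:moving}. The proof uses only
Subsections~\ref{subsec:extend} and~\ref{subsec:etale}.
\end{proof}

\begin{prop} \label{P:algebraic}
If $L \neq K_0$ is a period field, then there are period fields $L' \supseteq L$
and $N \subseteq L'$ such that $\Theta(L')_M$ is the kernel of
$\Der(L') \to \Der(N)$.
\end{prop}
\begin{proof}
See Subsection~\ref{subsec:algebraic}.
\end{proof}

\begin{lemma} \label{L:maximal}
Let $\cV$ be a positive bundle, and let $\alpha: \cV_M \to \Der(L)/\Theta(L)_M$
be a $\phi$-equivariant linear map which carries each $\cV_y$ into the image of
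$T_y(L)$. Then $\alpha = 0$.
\end{lemma}
\begin{proof}
Let $\Theta'$ be the saturation of $\Theta = \Theta(L)$ in $\cH$. The image of
$\cV$ is a positive subsheaf $\cQ$ of $\cH/\Theta'$; let $\cG$ be its inverse
image in $\cH$. For each $y$, the module $\cG_y \cap T_y(L)$ contains $\Theta_y$
and surjects onto $\cQ_y$. It therefore has finite colength in $\cG_y$, and equals
$\cG_y$ whenever $\Theta_y = \Theta'_y$. These modules are thus the completed
stalks of a subsheaf of $\cG$, which is an extension of $\cQ$ by a sheaf between
$\Theta$ and $\Theta'$. That subsheaf is positive, so it equals $\Theta$, and
$\cQ = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:positive}]
We may assume $L \neq K_0$. Choose $L'$ and $N$ as in
Proposition~\ref{P:algebraic}. Restriction identifies $\Der(L')/\Theta(L')_M$
with $\Der(N)$, and by definition it maps $T_y(L')$ onto $T_y(N)$.
Lemma~\ref{L:maximal}, applied to $L'$ and $\cV = \Theta(N)$, gives
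$\Theta(N) = 0$. By Proposition~\ref{P:nonzero}, $N = K_0$. Hence
$\Theta(L')_M = \Der(L')$, and we conclude because $\Der(L') \to \Der(L)$ is
surjective.
\end{proof}

\subsection{Prolongation}
\label{subsec:prolong}

The derivations in $\Theta(L)$ need not take values in $L$. We enlarge $L$ so
that they can be composed.

\begin{defn}
Choose $z_1, \dots, z_r \in L$ such that $\Theta(L)_M$ has a basis
$\partial_1, \dots, \partial_r$ with $\partial_a z_b = \delta_{ab}$. Let $L^+$ be
the field generated over $L$ by the $\partial_a(L)$. It is the compositum of $L$
with the field of definition of the inverse image of $\Theta(L)_M$ in
$D \otimes M$. Thus $L^+$ is a period field, independent of the choices.
\end{defn}

\begin{lemma} \label{L:prolong}
The kernel of $\Theta(L^+) \to \Theta(L)$ is negative. Consequently
$\deg \Theta(L^+) \leq \deg \Theta(L)$, with equality only if this map is an
isomorphism.
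\end{lemma}
\begin{proof}
Let $\cK$ be the largest nonnegative subbundle of the kernel. An element
$\delta \in \cK_M$ kills $L$, so $\delta \circ \partial_a$ is a derivation on
$L$. Define
\[
\beta: \cK_M \otimes \Theta(L)_M \to \Der(L)/\Theta(L)_M, \qquad
\delta \otimes \sum_a c_a \partial_a \mapsto \sum_a c_a\, \delta \circ \partial_a.
\]
This is the derivative along $\delta$ of the subspace $\Theta(L)_M$, so it is
independent of the basis and $\phi$-equivariant.

Let $\delta \in \cK_y$ and $\delta' = \sum_a c_a \partial_a \in \Theta(L)_y$.
Extend them to analytic derivations $\tilde\delta$ and $\tilde\delta'$. On $L$ we
have
\[
[\tilde\delta, \tilde\delta']
= \sum_a \tilde\delta(c_a)\, \partial_a + \sum_a c_a\, \delta \circ \partial_a.
\]
The left side is analytic, so $\beta(\delta \otimes \delta')$ lies in the image of
$T_y(L)$. Since $\cK \otimes \Theta(L)$ is positive, Lemma~\ref{L:maximal} gives
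$\beta = 0$. For $\delta \in \cK_M$, the derivation $\delta \circ \partial_a$ thus
lies in $\Theta(L)_M$. It kills all the $z_b$, so it is zero. Hence $\delta$ kills
$L^+$, and $\cK = 0$. The last assertion follows from Remark~\ref{R:slopes}.
\end{proof}

\begin{notation} \label{N:tower}
Suppose $L \neq K_0$, and form the sequence $L, L^+, L^{++}, \dots$. By
Proposition~\ref{P:nonzero} and Lemma~\ref{L:prolong}, the degrees of the
corresponding bundles form a nonincreasing sequence of positive integers. After
discarding finitely many terms, we obtain period fields
$L \subseteq L_0 \subseteq L_1 \subseteq \cdots$, with $L_{i+1} = L_i^+$, for
which all the maps $\Theta(L_{i+1}) \to \Theta(L_i)$ are isomorphisms.

Write $\Theta$ for this bundle and $r$ for its rank, and put
$L_\infty = \bigcup_i L_i$. Choose $z_1, \dots, z_r \in L_0$ and the dual basis
$\partial_1, \dots, \partial_r$ of $\Theta_M$. Then $L_{i+1}$ is generated over
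$L_i$ by the $\partial_a(L_i)$. In particular, the $\partial_a$ are derivations
of $L_\infty$ into itself.
\end{notation}

\begin{lemma} \label{L:commute}
The derivations $\partial_1, \dots, \partial_r$ of $L_\infty$ commute.
\end{lemma}
\begin{proof}
Fix $i$. The rule
$\partial_a \otimes \partial_b \mapsto [\partial_a, \partial_b]$ defines a linear
map
\[
\gamma: \Theta_M \otimes \Theta_M \to \Der(L_i)/\Theta_M.
\]
It is unchanged by a change of basis over $L_\infty$, so it is
$\phi$-equivariant. Given $\delta, \delta' \in \Theta_y$, extend their
restrictions to $L_{i+1}$ to analytic derivations. On $L_i$, the bracket of these
extensions is congruent to $\gamma(\delta \otimes \delta')$ modulo the span of
the $\partial_a$. Hence $\gamma = 0$ by Lemma~\ref{L:maximal}. Since
$[\partial_a, \partial_b]$ also kills $z_1, \dots, z_r$, it vanishes on $L_i$.
\end{proof}

\subsection{Algebraicity of the leaves}
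\label{subsec:algebraic}

\begin{proof}[Proof of Proposition~\ref{P:algebraic}]
Use Notation~\ref{N:tower}, and present $L_0$ by a section $\bv$ of $\cE(D)$ as in
Definition~\ref{D:period field}. Put $\cW_m = \cE(\Sym^m D^\vee)$. Write an
element of $(\cW_m)_M$ as $P = \sum_\alpha c_\alpha P_\alpha$, where the
$P_\alpha$ are the monomials of degree $m$ and $c_\alpha \in M$. For a multi-index
$\beta$, put
\[
P^{(\beta)} = \sum_\alpha c_\alpha\,
\partial^\beta\bigl(P_\alpha(1, f_1, \dots, f_n)\bigr) \in M.
\]
The condition that $P^{(\beta)} = 0$ for all $|\beta| < j$ is independent of the
coordinates on $D$, and of the basis of the $L_\infty$-span of the $\partial_a$.
It is therefore $\phi$-stable, and defines a subbundle $\cW_m^j$ of $\cW_m$. For
the same reason, the terms $v_0^m P^{(\beta)}$ with $|\beta| = j$ define a
$\phi$-equivariant injection
\begin{equation} \label{eq:leading}
(\cW_m^j/\cW_m^{j+1})_M \to (\Sym^j \Theta)^\vee_M.
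\end{equation}

We check that \eqref{eq:leading} is a map of bundles. Fix $y$, and choose
coordinates with $v_0$ a unit at $y$. Let $P \in (\cW_m^j)_y$ and
$\delta_1, \dots, \delta_j \in \Theta_y$. Extend the restriction of each
$\delta_i$ to $L_j$ to an analytic derivation $\tilde\delta_i$. On $L_0$, the
operator $\tilde\delta_1 \cdots \tilde\delta_j$ is a linear combination of the
$\partial^\beta$ with $|\beta| \leq j$, whose part of order $j$ is
$\delta_1 \cdots \delta_j$. As $P^{(\beta)} = 0$ for $|\beta|<j$, the value of
\eqref{eq:leading} at $P$ and $\delta_1 \cdots \delta_j$ is
\[
v_0^m \sum_\alpha c_\alpha\, \tilde\delta_1 \cdots \tilde\delta_j
\bigl(P_\alpha(1, f_1, \dots, f_n)\bigr),
\]
which lies in $\cO_y$.

Let $J_m = \bigcap_j (\cW_m^j)_M$. Let $\rho_j$ be the rank of
$\cW_m^j/\cW_m^{j+1}$, so that $\rho = \sum_j \rho_j$ is the codimension of $J_m$.
Let $\lambda > 0$ be the least slope of $\Theta$. Choose $b>0$ such that all
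slopes of $\cW_1$ are at least $-b$; then every quotient bundle of $\cW_m$ has
slope at least $-bm$. Taking degrees in \eqref{eq:leading} gives
\[
-bm\rho \leq -\lambda \sum_j j \rho_j.
\]
So the indices $j \leq 2bm/\lambda$ contribute at least half of $\rho$. Since
$\rho_j \leq \rank \Sym^j \Theta$, we get $\rho = O(m^r)$.

By the Leibniz rule, $J = \bigoplus_m J_m$ is a homogeneous ideal. We have just
shown that it defines a projective scheme of dimension at most $r$. This scheme
contains the point $(1: f_1: \cdots: f_n)$. Let $N$ be the field of definition of
$J_0 \oplus \cdots \oplus J_{m_0}$, with $m_0$ so large that these spaces generate
$J$. Then $N$ is a period field, and $L' = L_0 N$ has transcendence degree at most
$r$ over $N$.

The equations defining $J_m$ have coefficients in $L_\infty$, so
$N \subseteq L_\infty$. Differentiating these equations shows that the
$L_\infty$-points of $J_m$ are stable under applying $\partial_a$ to the
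coefficients $c_\alpha$. Apply this to a basis in reduced echelon form: the
derivative of a basis vector has all pivot coordinates zero, so it vanishes. Hence
the $\partial_a$ kill $N$.

It follows that $z_1, \dots, z_r$ is a transcendence basis of $L'$ over $N$, and
that $\partial_a = \partial/\partial z_a$ on $L'$. Thus the $\partial_a$ preserve
$L'$, and so $L'$ contains every $L_i$. As $L'$ is a finitely generated subfield
of $L_\infty$, it equals $L_i$ for large $i$. Therefore $\Theta(L') = \Theta$, and
$\Theta_M$ consists of all the derivations of $L'$ which kill $N$.
\end{proof}

\subsection{Extending analytic derivations}
\label{subsec:extend}

It remains to prove Proposition~\ref{P:nonzero}. We first give a criterion for a
derivation to lie in $T_y(L)$. In this subsection and the next, fix $y$, write
$\cO = \cO_y$, and let $C$ be its residue field.

\begin{defn}
A \emph{germ} at $\overline{a} \in C^r$ is a function on a $K_0$-affinoid $U$ which
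is \'etale over $\Aff^r$ and is equipped with a $C$-point above $\overline{a}$.
Germs are identified under pullback along maps of such pointed affinoids. They can
be differentiated and composed, and a germ which does not vanish at $\overline{a}$
is invertible. If $a \in \cO^r$ lifts $\overline{a}$, then by Hensel's lemma the
$C$-point of $U$ lifts uniquely to an $\cO$-point above $a$. Thus each germ $h$
has a value $h(a) \in \cO$.

Call $\overline{a}$ \emph{free} if the only germ vanishing at $\overline{a}$ is
zero. Call a subset of $C$ free if all of its finite subsets are free.
\end{defn}

\begin{lemma} \label{L:free}
If $\overline{a} \in C^r$ is free and $(\overline{a}, \overline{b}) \in C^{r+1}$
is not, then $\overline{b} = h(\overline{a})$ for some germ $h$.
\end{lemma}
\begin{proof}
Let $g \neq 0$ be a function on a connected \'etale affinoid $U \to \Aff^{r+1}$
which vanishes at a point above $(\overline{a}, \overline{b})$. Let $Z$ be the
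last coordinate. Suppose that $\partial_Z^i g$ vanishes at this point and
$\partial_Z^{i+1} g$ does not. Then the zero locus of $\partial_Z^i g$ is \'etale
over $\Aff^r$ near the point, and we take $h = Z$.

If there is no such $i$, let $C_0 \subseteq C$ be the completed algebraic closure
of $K_0(\overline{a})$. The fibre of $U$ over $\overline{a}$ is a smooth curve
over $C_0$ with \'etale coordinate $Z$. The function $g$ vanishes to infinite
order at a $C$-point of this curve, and hence on a connected component. That
component contains a disc in the $Z$-line, so it has a point where $Z$ is
algebraic over $K_0(\overline{a})$. Near this new point, the minimal polynomial of
the value of $Z$ cuts out a connected affinoid hypersurface $H$ which is \'etale
over $\Aff^r$. The restrictions to $H$ of the $\partial_Z^i g$ are germs vanishing
at $\overline{a}$, so they are all zero. Since $\partial_Z$ is transverse to $H$,
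this forces $g = 0$, a contradiction.
\end{proof}

\begin{prop} \label{P:extend}
Let $R$ be a $K_0$-subalgebra of $\cO$ with the following properties.
\begin{enumerate}
\item[(a)] For every tuple $a$ in $R$ and every germ $h$ at $\theta(a)$, we have
$h(a) \in R$.
\item[(b)] If $a \in \cO$ and $a^e \in \Frac R$ for some $e \geq 1$, then
$a \in R$.
\end{enumerate}
Then any $K_0$-derivation $\partial: R \to \cO$ satisfying the chain rule for
germs extends to an analytic derivation of $\cO$.
\end{prop}
\begin{proof}
Choose a maximal free subset of $\theta(R)$, and lift it to a subset $\Sigma$ of
$R$. Enlarge $\Sigma$ to a lift $\Sigma' \subset \cO$ of a maximal free subset of
$C$. The values of germs on tuples from $\Sigma$ form a field $E \subseteq R$, and
those on tuples from $\Sigma'$ form a field $E' \subset \cO$. By
Lemma~\ref{L:free}, $\theta(E) = \theta(R)$ and $\theta(E') = C$. A germ at a free
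tuple is determined by its value. The chain rule therefore defines a derivation
$\partial': E' \to \cO$ which agrees with $\partial$ on $\Sigma$ and vanishes on
$\Sigma' \setminus \Sigma$. It agrees with $\partial$ on $E$.

If $R \cap \gothm = 0$, then $R = E$; choose any uniformizer $\tau$ of $\cO$ and
put $\partial'\tau = 0$. Otherwise $R$ contains a uniformizer $\tau$ by (b),
because an element of $\cO$ of order $e$ is an $e$-th power; put
$\partial'\tau = \partial\tau$. In both cases, extend $\partial'$ to
$\cO = E'[[\tau]]$ by $\tau$-adic continuity. In the second case, (b) gives
$R = E[\tau] + \tau^j R$ for all $j$. Both derivations carry $\tau^j R$ into
$\tau^{j-1}\cO$, so $\partial'$ extends $\partial$.

Since germs can be composed, $\partial'$ satisfies the chain rule on tuples in
$E'$. Taylor's formula then gives the chain rule on tuples in
$\cO = E' + \tau\cO$.
\end{proof}

\subsection{\'Etale neighborhoods}
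\label{subsec:etale}

We next describe $T_y(L)$ using only functions defined over a field of definition
of $\bv$. Let $F_1 \subseteq F$ be a complete, algebraically closed, nontrivially
valued subfield containing $k$, and put $B_1 = B_{F_1,I}$. We do not assume that
$y$ lies over a closed point of $X_{F_1}$.

\begin{defn}
An \emph{\'etale $B_1$-algebra} is one of the form
\[
\cB = B_1\langle Z_1, \dots, Z_s \rangle/(g_1, \dots, g_s)
\]
in which the Jacobian determinant is invertible. These are the affinoid \'etale
algebras in the sense of Huber \cite[\S 1.7]{huber}. They are stable under
composition, base change, rational localization and passage to direct factors. A
\emph{neighborhood} of $y$ is a connected \'etale $B_1$-algebra equipped with a
continuous $B_1$-algebra map to $C$. By Hensel's lemma, this map lifts uniquely to
$\cO$. Any two neighborhoods map to a third.
\end{defn}

\begin{remark} \label{R:noetherian}
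We use two facts about these rings.
\begin{itemize}
\item Tate algebras over $B_1$ are noetherian, so their ideals are closed, and
connected \'etale $B_1$-algebras are Dedekind domains
\cite[Theorem~4.10 and \S 8]{kedlaya-noeth}.
\item Every maximal ideal of a Tate algebra over $B_1$ contracts to a maximal
ideal of $B_1$ \cite[\S 8]{wear}; see also \cite[Corollary~2.7]{km}.
\end{itemize}
\end{remark}

\begin{lemma} \label{L:neighborhood}
For any neighborhood $\cB$, the map $\cB \to \cO$ is injective. If $a \in \cO$ and
$a^e \in \Frac \cB$ for some $e \geq 1$, then $a$ lies in some neighborhood.
\end{lemma}
\begin{proof}
By Remark~\ref{R:noetherian}, every nonzero prime of $\cB$ contains a generator
$\xi$ of a maximal ideal of $B_1$. Since $B_1 \to \cO$ is injective, so is
$\cB \to \cO$.

Let $\gothq$ be the kernel of $\cB \to C$. If $\gothq \neq 0$, then it contains
such an element $\xi$. This is a uniformizer of $\cO$. It is also a uniformizer of
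$\cB_\gothq$, because $\cB/\xi$ is \'etale over a field. We may assume $a \neq 0$.
After dividing $a$ by a power of $\xi$ if $\gothq \neq 0$, we can write
$a^e = b/c$ with $b, c \in \cB \setminus \gothq$. Then $a$ is a root of
$cZ^e - b$ which is simple modulo $\gothm$, so it lies in a neighborhood.
\end{proof}

\begin{defn}
Suppose that $L$ is presented by a section $\bv$ defined over $F_1$. Choose
coordinates with $v_0$ a unit at $y$, and identify $\cH_y$ with $\cO^n$ in such a
way that $\partial$ corresponds to $\partial f = (\partial f_1, \dots, \partial f_n)$.

A \emph{good algebra} is a $K_0$-affinoid algebra $A$, with a continuous injection
into a neighborhood of $y$, such that $A$ contains $f_1, \dots, f_n$ and the
$df_i$ span $\Omega_A \otimes_A \Frac A$. Here $\Omega_A$ is the module of
continuous differentials over $K_0$. We view $A$ as a subring of $\cO$, and put
\[
\Lambda_A = \{\partial f : \partial \in \Hom_A(\Omega_A, \cO)\} \subseteq \cH_y.
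\]
\end{defn}

\begin{lemma} \label{L:good}
Any submodule of $\cH_y$ of finite colength which contains $T_y(L)$ contains
$\Lambda_A$ for some good algebra $A$.
\end{lemma}
\begin{proof}
For large $j$, the image of a Tate algebra under $Z_i \mapsto p^j f_i$ is good.
Any two good algebras lie in a third, namely the image of their completed tensor
product. Let $R$ be the union of the good algebras.

We check the conditions of Proposition~\ref{P:extend}. Given a tuple $a$ in a good
algebra $A$ and a germ $h$ defined on $U \to \Aff^r$, pull $U$ back along $a$ to
obtain an \'etale $A$-algebra. Its image in $\cO$ is good and contains $h(a)$.
This proves (a). If $a \in \cO$ and $a^e \in \Frac A$, then $a$ lies in a
neighborhood by Lemma~\ref{L:neighborhood}. For large $j$, the image of
$A\langle Z \rangle$ under $Z \mapsto p^j a$ is then good. This proves (b).

Now take a vector lying in every $\Lambda_A$. On each good algebra, it is induced
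by a unique element of $\Hom_A(\Omega_A, \cO)$. These patch to a derivation
$R \to \cO$ satisfying the chain rule for germs. By Proposition~\ref{P:extend},
the vector lies in $T_y(L)$. Hence $\bigcap_A \Lambda_A \subseteq T_y(L)$. The
$\Lambda_A$ form a filtered decreasing family of submodules of a finite module
over a complete local ring, so the claim follows from Chevalley's lemma (that is,
from linear compactness).
\end{proof}

\subsection{Moving a section}
\label{subsec:moving}

We prove Proposition~\ref{P:nonzero} by applying field embeddings to $\bv$. There
are very many nearby conjugates of $\bv$, and their differences nearly satisfy the
conditions defining $\Theta(L)$. If $\Theta(L)$ were zero, these conjugates would
be parametrized by a subset of a finite-dimensional $\QQ_p$-vector space.

\begin{notation}
Let $L \neq K_0$ be presented by $\bv \in H^0(\cE(D))$. Fix a complete
algebraically closed extension $F'$ of $F$ whose residue field has cardinality
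greater than $2^{\aleph_0}$. The space $H^0(X_{F'}, \cE(D))$ is a Banach space
over $\QQ_p$ for the norm induced from $D \otimes B_{F',I}$. For a subfield $F_1$
of $F$ as in Subsection~\ref{subsec:etale}, give the set of isometric
$k$-embeddings $\sigma: F_1 \to F'$ the topology of pointwise convergence. Write
$\iota$ for the inclusion.
\end{notation}

\begin{lemma} \label{L:many}
We can choose $F_1$ so that $\bv$ is defined over $F_1$, and so that $\sigma\bv$
takes more than $2^{\aleph_0}$ values on every neighborhood of $\iota$.
\end{lemma}
\begin{proof}
By the Dieudonn\'e--Manin classification, we can choose $e \geq 1$ and a basis of
$D$ so that each coordinate of $\bv$ lies in some $B^{\phi^e = p^j}$. This space
is $0$ for $j<0$ and $\QQ_{p^e}$ for $j=0$. For $j > 0$, each nonzero element is a
product of $j$ elements of $B^{\phi^e=p}$, uniquely up to order and factors in
$\QQ_{p^e}^\times$ \cite[Th\'eor\`eme~6.2.1]{ff}. Moreover,
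$u \mapsto \sum_{i \in \ZZ} p^{-i} [u^{p^{ei}}]$ is a bijection from the maximal
ideal of $\gotho_F$ to $B^{\phi^e=p}$ \cite[Proposition~II.2.2]{fs}. Factoring the
coordinates of $\bv$ thus produces finitely many pseudouniformizers
$u_1, \dots, u_s$ of $F$, with $s>0$ because $L \neq K_0$. Let $F_1$ be the
completed algebraic closure of $k(u_1, \dots, u_s)$. Then $\bv$ is defined over
$F_1$, and $\sigma\bv$ determines the $\sigma u_i$ up to at most $2^{\aleph_0}$
possibilities.

Let $i$ be minimal such that $F_1$ is the completed algebraic closure of
$k(u_1, \dots, u_i)$. Put $u = u_i$, and let $F_0$ be the completed algebraic
closure of $k(u_1, \dots, u_{i-1})$. The distance from $u$ to $F_0$ is positive.
If $u' \in F'$ is closer to $u$ than this distance, then $|u' - c| = |u - c|$ for
all $c \in F_0$. Hence $u \mapsto u'$ defines an isometric $F_0$-embedding of the
completion of $F_0(u)$, which tends pointwise to the inclusion as $u' \to u$.

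Any finite subset of $F_1$ can be approximated within a finite separable extension
of this completion. By continuity of roots, the embedding extends to that
extension so as to move a primitive element arbitrarily little, once $u'$ is close
enough to $u$. It then extends to $F_1$, and all these extensions are isometric.
Thus, on any neighborhood of $\iota$, the values of $\sigma u$ include a ball in
$F'$. Such a ball has more than $2^{\aleph_0}$ elements.
\end{proof}

Fix such an $F_1$. For a closed point $y$ of $X$, let $\cO'_y$ be the completed
local ring of $X_{F'}$ at the point above $y$.

\begin{lemma} \label{L:secant}
Let $\Lambda \subseteq \cH_y$ be a submodule of finite colength containing
$T_y(L)$. As $\sigma, \sigma' \to \iota$, the image of
$\bw = \sigma\bv - \sigma'\bv$ in the Banach space
$(\cH_y/\Lambda) \otimes \cO'_y$ is $o(\|\bw\|)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:good}, $\Lambda$ contains $\Lambda_A$ for a good algebra $A$. Let
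$\cB = B_1\langle Z \rangle/(g)$ be a neighborhood containing $A$, in which $v_0$
is invertible. Put $\cB' = B_{F',I}\langle Z \rangle/(g)$.

Each $\sigma$ induces an isometric $K_0$-algebra map $B_1 \to B_{F',I}$, and these
maps tend pointwise to the inclusion. In particular $\sigma(g) \to g$. Since the
Jacobian is invertible, Newton's method gives a solution of $\sigma(g) = 0$ in
$\cB'$ which tends to $Z$. So for $\sigma$ near $\iota$, we may extend $\sigma$ to
a map $\cB \to \cB'$. These extensions are uniformly bounded and tend pointwise to
the natural map.

Let $\cB''$ be the image of $\cB'$ in $\cO'_y$, with the quotient norm. It is a
noetherian Banach domain containing $A$; we compute in it from now on. Let
$a = (a_1, \dots, a_m)$ be a system of affinoid generators of $A$, and put
$\Delta = \sigma a - \sigma' a$. For $h \in K_0\langle Z_1, \dots, Z_m \rangle$,
expanding $h(Z) - h(Z')$ in the differences $Z_i - Z'_i$ gives
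\[
\sigma(h(a)) - \sigma'(h(a)) = dh(a)\, \Delta + o(\|\Delta\|).
\]
Apply this to generators of the ideal of relations among the $a_i$, and to series
representing the $f_i$. Denoting the two Jacobian matrices over $A$ by $J_0$ and
$J_1$, we obtain
\begin{equation} \label{eq:secant}
J_0 \Delta = o(\|\Delta\|), \qquad
J_1 \Delta = \sigma f - \sigma' f + o(\|\Delta\|).
\end{equation}
Also $\sigma f - \sigma' f = O(\|\bw\|)$. More precisely, it differs by
$o(\|\bw\|)$ from the vector $((w_i - f_i w_0)/v_0)_i$, which represents the image
of $\bw$ in $\cH_y \otimes \cO'_y$.

Since $A$ is good, the rows of $J_0$ and $J_1$ span $(\Frac A)^m$. So
\eqref{eq:secant} yields a nonzero $b \in A$ with
$b\Delta = O(\|\bw\|) + o(\|\Delta\|)$. Multiplication by $b$ on $\cB''$ is
injective with closed image, so it is bounded below by the open mapping theorem.
Hence $\Delta = O(\|\bw\|)$, and both error terms in \eqref{eq:secant} are
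$o(\|\bw\|)$.

Finally, $J_1$ carries the kernel of $J_0$ on $\cO_y^m$ onto
$\Lambda_A \subseteq \Lambda$. By the theory of elementary divisors, the map
$\cO_y^m \to \cH_y/\Lambda$ given by $J_1$ therefore factors through the image of
$J_0$ modulo $\gothm^j$, for some $j$. The same holds over $\cO'_y$. Linear maps
between finite modules over the noetherian Banach ring $\cO'_y/\gothm^j\cO'_y$ are
strict. So the image of $J_1\Delta$ in $(\cH_y/\Lambda) \otimes \cO'_y$ is
$O(\|J_0\Delta\|)$, which is $o(\|\bw\|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:nonzero}]
Consider the subsheaves $\cG \subseteq \cH$ of finite colength such that $\cG_y$
contains $T_y(L)$ for every $y$. We claim that $\cG^+ \neq 0$ for each of them.

Suppose that $\cG^+ = 0$. Work on $X_{F'}$, put $\cE = \cE(D)$, and let
$\tilde\cG \subseteq \cE$ be the inverse image of $\cG$. It is an extension of
$\cG$ by the structure sheaf, so its dual is nonnegative and hence globally
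generated. Choosing $n+1$ general sections of the dual, we embed $\tilde\cG$ in a
trivial bundle $\cV$ of the same rank, by a map which is an isomorphism along the
support of $\cE/\tilde\cG$. Put $\cE' = \cE + \cV$. Then
$\cE'/\cV = \cE/\tilde\cG$, so there is an exact sequence of Banach spaces
\[
0 \to \QQ_p^{n+1} \to H^0(\cE') \stackrel{\rho}{\to} H^0(\cE/\tilde\cG) \to 0.
\]
Let $\lambda: H^0(\cE') \to \QQ_p^{n+1}$ be a continuous retraction. The subspace
$H^0(\cE)$ of $H^0(\cE')$ is closed. By the open mapping theorem, there is a
constant $b$ such that
\[
\|\bw\| \leq b \max\{\|\rho(\bw)\|, \|\lambda(\bw)\|\}
\qquad (\bw \in H^0(\cE)).
\]
For $\bw = \sigma\bv - \sigma'\bv$, Lemma~\ref{L:secant} gives
$\rho(\bw) = o(\|\bw\|)$. Thus, on some neighborhood of $\iota$, the section
$\sigma\bv$ is determined by $\lambda(\sigma\bv) \in \QQ_p^{n+1}$. This
contradicts Lemma~\ref{L:many}, and proves the claim.

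Choose $\cG$ to minimize $\deg \cG^+$. For any other $\cG_1$ in our collection,
$(\cG \cap \cG_1)^+$ is a subsheaf of $\cG^+$ of no smaller degree, so it equals
$\cG^+$. Hence $\cG^+ \subseteq \cG_1$. It follows that
$(\cG^+)_y \subseteq T_y(L) + \gothm^j \cH_y$ for all $y$ and $j$, and so
$0 \neq \cG^+ \subseteq \Theta(L)$.
\end{proof}

\section{Bounding the destabilizing subbundle}
\label{sec:bound}

We return to a family $\pi: S \to \Fl^{\mathrm{an}}$ and a point $x$ as in
Theorem~\ref{T:inequality}, which we assume is not admissible.

\subsection{Overview}
\label{subsec:bound overview}

\begin{notation}
Write $d = d(x)$ and $c = c(x)$. Choose $U$ attaining the minimum in
Notation~\ref{N:dc}, and put $A = \cO(U)/\gothq_x$. After shrinking $U$, we may
assume that $A$ is smooth over $K$ with $d$ \'etale coordinates. The filtration of
$D \otimes A$ still satisfies transversality. Lifting the coordinates gives a lift
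$\tilde{x}: A \to \cO_\infty$ of $x$. Since $A \to C$ is injective, $\tilde{x}$
makes $\Frac A$ a subfield of $\cO_\infty$. We use this lift to form $\Xi = \Xi_x$
and $\cE = \cE_x$.

Let $\cE^i \subseteq \cE$ be the subbundle with $\cE^i_M = D^i \otimes M$. Since
the filtration is defined over a subfield of $\cO_\infty$, we have
\begin{equation} \label{eq:wa}
\deg \cE^i = t_H(D^i,x) - t_N(D^i) \leq 0.
\end{equation}
As $\cE$ has degree $0$ and is not trivial, $\cF = \cE^+$ is nonzero. Put
$\cQ = \cE/\cF$. The slopes of $\cQ$ are at most $0$, so $\cF^\vee \otimes \cQ$ is
negative. In the symplectic case, $\cE$ has a perfect alternating pairing with
values in $\cO_X$, and $\cF$ is isotropic because it is positive.
\end{notation}

\begin{defn}
The space $(\cF^\vee \otimes \cQ)_M$ is the tangent space to the Grassmannian of
$D$ at the point $\cF_M$. We define two subbundles of $\cF^\vee \otimes \cQ$.

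Let $L$ be the period field generated by $t$ and the field of definition of
$\cF_M$. Differentiating $\cF_M$ gives a $\phi$-equivariant map
\[
\kappa: \Der(L) \to (\cF^\vee \otimes \cQ)_M.
\]
Explicitly, extend $\partial$ to $M$, let it act on $D \otimes M$ through the
second factor, and take the induced linear map $\cF_M \to \cQ_M$. The map $\kappa$
is injective on the derivations which kill $t$. Let $\cT$ be the subbundle
corresponding to the image of those derivations.

Let $P \subseteq G$ be the parabolic subgroup stabilizing the $D^i$, and let
$\gothp$ be its Lie algebra. This is an isocrystal, and $\cE(\gothp)$ is
nonnegative by our ordering of the slopes. Let $\cP$ be the subbundle
corresponding to the image of $\gothp \otimes M$ in $(\cF^\vee \otimes \cQ)_M$.

The group $P$ has finitely many orbits on the Grassmannian (of isotropic
subspaces, in the symplectic case), all defined over $K_0$. The point $\cF_M$ lies
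on one of them, whose tangent space there is $\cP_M$. Hence $\cT \subseteq \cP$.
\end{defn}

\begin{prop} \label{P:analytic bound}
We have $\deg \cT \geq -d$.
\end{prop}
\begin{proof}
See Subsection~\ref{subsec:analytic bound}.
\end{proof}

\begin{prop} \label{P:algebraic bound}
We have $\deg \cP \geq \deg \cT - wc$.
\end{prop}
\begin{proof}
See Subsection~\ref{subsec:algebraic bound}.
\end{proof}

\begin{prop} \label{P:degree}
We have $\deg \cP \leq -2$. In the linear case with $D$ isoclinic,
$\deg \cP \leq -n$.
\end{prop}
\begin{proof}
See Subsection~\ref{subsec:degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:inequality}]
Propositions~\ref{P:analytic bound} and~\ref{P:algebraic bound} give
$d + wc \geq -\deg \cP$. Now apply Proposition~\ref{P:degree}.
\end{proof}

\subsection{Moving within the base}
\label{subsec:analytic bound}

An analytic derivation can only move $x$ in the $d$ directions tangent to $A$.
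This is the source of the first bound.

\begin{proof}[Proof of Proposition~\ref{P:analytic bound}]
The rule $\partial \mapsto \partial t$ defines a map of bundles
$\Theta(L) \to \cO(1)$; let $\Theta_1$ be its kernel. Since $\Theta(L)$ is
positive and nonzero,
\[
\deg \Theta_1 \geq \deg \Theta(L) - 1 \geq 0.
\]
By Theorem~\ref{T:positive}, $\kappa$ identifies $(\Theta_1)_M$ with $\cT_M$. At a
point $y \neq \infty$, any derivation of $\cO_y$ preserves
$\cE_y = D \otimes \cO_y$, so $\kappa$ carries $(\Theta_1)_y$ into $\cT_y$.

Let $\partial$ be an analytic derivation of $\cO_\infty$ with $\partial t = 0$. On
$A$ it has the form $\sum_{j=1}^d b_j\, \partial/\partial x_j$, where the $x_j$
are the \'etale coordinates and $b_j = \partial x_j \in \cO_\infty$. By
transversality, $\partial$ carries $\Xi$ into $t^{-1}\Xi$. The induced linear map
$\Xi \to t^{-1}\Xi/\Xi$ depends only on the residues
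$\theta(b_1), \dots, \theta(b_d)$, and depends on them linearly. Thus the image of
$(\Theta_1)_\infty$ modulo $(\cF^\vee \otimes \cQ)_\infty$ has length at most $d$.

Consequently, $\kappa$ embeds a subsheaf of $\Theta_1$ of colength at most $d$
into $\cT$, which has the same rank. So $\deg \cT \geq \deg \Theta_1 - d \geq -d$.
\end{proof}

\subsection{Moving within the flag variety}
\label{subsec:algebraic bound}

An arbitrary derivation, by contrast, can move $\pi(x)$ in every direction tangent
to its algebraic Zariski closure.

\begin{proof}[Proof of Proposition~\ref{P:algebraic bound}]
Let $V \subseteq \Fl$ be the Zariski closure of $\pi(x)$. Its function field
embeds in $\Frac A \subset \cO_\infty$. Let $T_V \subseteq T_{\Fl}$ be the tangent
spaces of $V$ and $\Fl$ at the generic point of $V$, tensored with $\cO_\infty$.
The action of $G$ gives a surjection
$\operatorname{Lie}(G) \otimes \cO_\infty \to T_{\Fl}$. Let
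$\gothp' \subseteq \gothp \otimes \cO_\infty$ be the inverse image of
$T_V + t^w T_{\Fl}$. It has colength at most $wc$.

Given $\xi \in \gothp'$, write $\xi = \xi_0 + t^w \xi_1$ with
$\xi_0, \xi_1 \in \operatorname{Lie}(G) \otimes \cO_\infty$ and with $\xi_0$
mapping into $T_V$. The image of $\xi_0$ is a $K$-derivation
$K(V) \to \cO_\infty$. Extend it to a coefficient field of $\cO_\infty$ containing
$K(V)$, and then to a derivation $\partial$ of $\cO_\infty$ with $\partial t = 0$.
(This derivation need not be analytic.)

By construction, the operator $\partial - \xi_0$ on $D \otimes \cO_\infty$
preserves the filtration. It commutes with $t$, so it preserves $\Xi$. The
operator $t^w \xi_1$ also preserves $\Xi$, by the definition of $w$. Hence
$\partial - \xi$ preserves $\Xi$. It follows that the image of $\xi$ in
$\cP_\infty[1/t]$ differs from $\kappa(\partial) \in \cT_\infty[1/t]$ by an
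element of $(\cF^\vee \otimes \cQ)_\infty$. As $\cP$ is saturated, that element
lies in $\cP_\infty$. Therefore $\xi$ maps into $(\cP/\cT)_\infty$.

Let $\cV \subseteq \cE(\gothp)$ be the subsheaf which has completed stalk
$\gothp'$ at $\infty$ and agrees with $\cE(\gothp)$ elsewhere. We have shown that
the action of $\gothp$ defines a generically surjective map of bundles
$\cV \to \cP/\cT$. Its kernel is a subsheaf of the nonnegative bundle
$\cE(\gothp)$, and so has degree at most $\deg \cE(\gothp)$. Thus
\[
\deg(\cP/\cT) \geq \deg \cV - \deg \cE(\gothp) \geq -wc. \qedhere
\]
\end{proof}

\subsection{The degree calculation}
\label{subsec:degree}

\begin{proof}[Proof of Proposition~\ref{P:degree}]
We begin with the linear case. Put $\cF^i = \cF \cap \cE^i$, and let $\cQ^i$ be
the saturation of the image of $\cE^i$ in $\cQ$. Write
$\cF_i = \cF^i/\cF^{i-1}$ and $\cQ_i = \cQ^i/\cQ^{i-1}$. Then $\cP$ consists of
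the maps $\cF \to \cQ$ carrying each $\cF^i$ into $\cQ^i$. It is thus a successive
extension of the bundles $\cF_j^\vee \otimes \cQ_i$ for $i \leq j$, and
\begin{equation} \label{eq:degree}
\deg \cP = \sum_j \rank(\cF_j) \deg(\cQ^j)
- \sum_i \rank(\cQ_i) \deg(\cF/\cF^{i-1}).
\end{equation}
Since $\cQ$ has no positive slope and $\cF$ is positive, every term contributes a
nonpositive amount.

Let $j$ be minimal with $\cF \subseteq \cE^j$. Then $\cF_j \neq 0$, and
$\cQ^j = \cE^j/\cF$ has degree at most $-1$ by \eqref{eq:wa}. So the first sum is
at most $-1$. Let $i$ be minimal with $\cQ_i \neq 0$. Then $i \leq j$, so
$\cF/\cF^{i-1}$ is nonzero, and the second sum is at least $1$. Hence
$\deg \cP \leq -2$. If $D$ is isoclinic, then $\cP = \cF^\vee \otimes \cQ$ has
degree $-n \deg \cF \leq -n$.

In the symplectic case, we have $(D^i)^\perp = D^{l-i}$. The pairing identifies
$\operatorname{Lie}(G)$ with a twist of $\Sym^2 D$, and $\gothp$ with
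$\sum_{i+j \leq l+1} D^i D^j$. Put $\cN = \cE/\cF^\perp \cong \cF^\vee$, a
negative bundle. Let $\cN^i$ be the saturation of the image of $\cE^i$ in $\cN$,
put $\cN_i = \cN^i/\cN^{i-1}$, and let $i_0$ be minimal with $\cN_{i_0} \neq 0$.

Suppose first that $2i_0 > l+1$. Then $\cN^i = 0$ for
$i = \lfloor (l+1)/2 \rfloor$, so $\cF$ lies in the isotropic subbundle
$\cE^{l-i}$. The restriction of $\gothp$ to $D^{l-i}$ consists of all
endomorphisms preserving the flag. Thus $\cP$ is the same bundle as in the linear
case, and \eqref{eq:degree} gives the result.

Suppose next that $2i_0 \leq l+1$. The projection
$\cF^\vee \otimes \cQ \to \cN \otimes \cN$ maps $\cP$ generically onto the
subbundle
\[
\cP' = \sum_{i+j \leq l+1} \cN^i \cN^j \subseteq \Sym^2 \cN.
\]
The kernel of $\cP \to \cP'$ is a subsheaf of a negative bundle, so
$\deg \cP \leq \deg \cP'$. The bundle $\cP'$ is a successive extension of the
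$\cN_i \otimes \cN_j$ with $i<j$ and $i+j \leq l+1$, and of the $\Sym^2 \cN_i$
with $2i \leq l+1$. Hence $\deg \cP' = \sum_i m_i \deg \cN_i$, where
\[
m_i = \begin{cases}
\rank(\cN^{l+1-i}) + 1 & 2i \leq l+1, \\
\rank(\cN^{l+1-i}) & 2i > l+1.
\end{cases}
\]
The $m_i$ are nonincreasing, with $m_{l+1} = 0$ and $m_{i_0} \geq 2$. Since
$\deg \cN^i \leq -1$ for $i \geq i_0$, summation by parts gives
\[
\deg \cP' = \sum_{i=i_0}^{l} (m_i - m_{i+1}) \deg \cN^i \leq -m_{i_0} \leq -2.
\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ax}
J. Ax, On Schanuel's conjectures, \textit{Ann. of Math.} \textbf{93} (1971),
252--268.

\bibitem{berger}
L. Berger, \'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules
filtr\'es, \textit{Ast\'erisque} \textbf{319} (2008), 13--38.

\bibitem{bm}
F. Bogomolov and M. McQuillan, Rational curves on foliated varieties, in
\textit{Foliation Theory in Algebraic Geometry}, Springer, 2016, 21--51.

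\bibitem{bost}
J.-B. Bost, Algebraic leaves of algebraic foliations over number fields,
\textit{Publ. Math. IH\'ES} \textbf{93} (2001), 161--221.

\bibitem{brinon}
O. Brinon, Repr\'esentations $p$-adiques cristallines et de de Rham dans le cas
relatif, \textit{M\'em. Soc. Math. Fr.} \textbf{112} (2008).

\bibitem{chen}
M. Chen, Fargues--Rapoport conjecture for $p$-adic period domains in the non-basic
case, arXiv:2004.01425.

\bibitem{cfs}
M. Chen, L. Fargues, and X. Shen, On the structure of some $p$-adic period
domains, \textit{Camb. J. Math.} \textbf{9} (2021), 213--267.

\bibitem{cf}
P. Colmez and J.-M. Fontaine, Construction des repr\'esentations $p$-adiques
semi-stables, \textit{Invent. Math.} \textbf{140} (2000), 1--43.

\bibitem{faltings-crys}
G. Faltings, Crystalline cohomology and $p$-adic Galois-representations, in
\textit{Algebraic Analysis, Geometry, and Number Theory}, Johns Hopkins Univ.
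Press, 1989, 25--80.

\bibitem{faltings-cover}
G. Faltings, Coverings of $p$-adic period domains,
\textit{J. Reine Angew. Math.} \textbf{643} (2010), 111--139.

\bibitem{ff}
L. Fargues and J.-M. Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de
Hodge $p$-adique, \textit{Ast\'erisque} \textbf{406} (2018).

\bibitem{fs}
L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence,
arXiv:2102.13459.

\bibitem{gh}
B. Gross and M. Hopkins, Equivariant vector bundles on the Lubin--Tate moduli
space, \textit{Contemp. Math.} \textbf{158} (1994), 23--88.

\bibitem{hartl-equal}
U. Hartl, Period spaces for Hodge structures in equal characteristic,
\textit{Ann. of Math.} \textbf{173} (2011), 1241--1358.

\bibitem{hartl-rz}
U. Hartl, On a conjecture of Rapoport and Zink, \textit{Invent. Math.}
\textbf{193} (2013), 627--696.

\bibitem{hk}
S. Howe and C. Klevdal, Admissible pairs and $p$-adic Hodge structures III:
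Variation and unlikely intersection, arXiv:2603.22610.

\bibitem{hl}
S. Howe and R. Li, $\QQ_p$-analytic intersections of $\mathbb{C}_p$-analytic
manifolds with perfectoid Banach--Colmez spaces, arXiv:2611.31104.

\bibitem{huber}
R. Huber, \textit{\'Etale Cohomology of Rigid Analytic Varieties and Adic Spaces},
Vieweg, 1996.

\bibitem{katz}
N. Katz, Slope filtration of $F$-crystals, \textit{Ast\'erisque} \textbf{63}
(1979), 113--163.

\bibitem{kedlaya-relative}
K.S. Kedlaya, Slope filtrations for relative Frobenius, \textit{Ast\'erisque}
\textbf{319} (2008), 259--301.

\bibitem{kedlaya-noeth}
K.S. Kedlaya, Noetherian properties of Fargues--Fontaine curves,
\textit{Int. Math. Res. Not.} (2016), 2544--2567.

\bibitem{kedlaya-notes}
K.S. Kedlaya, Notes on isocrystals, \textit{J. Number Theory} \textbf{237} (2022),
353--394.

\bibitem{kl}
K.S. Kedlaya and R. Liu, Relative $p$-adic Hodge theory: foundations,
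\textit{Ast\'erisque} \textbf{371} (2015).

\bibitem{km}
K.S. Kedlaya and Y. Mikami, On the relative Nullstellensatz in nonarchimedean
geometry, arXiv:2503.18183.

\bibitem{miyaoka}
Y. Miyaoka, Deformations of a morphism along a foliation and applications,
\textit{Proc. Sympos. Pure Math.} \textbf{46}, Part 1 (1987), 245--268.

\bibitem{moon}
Y.S. Moon, Relative crystalline representations and weakly admissible modules,
arXiv:1806.00867.

\bibitem{rz}
M. Rapoport and T. Zink, \textit{Period Spaces for $p$-divisible Groups}, Ann. of
Math. Studies 141, Princeton Univ. Press, 1996.

\bibitem{scholze}
P. Scholze, $p$-adic Hodge theory for rigid-analytic varieties,
\textit{Forum Math. Pi} \textbf{1} (2013), e1.

\bibitem{wear}
P. Wear, Properties of extended Robba rings, arXiv:1709.06221.

\end{thebibliography}

\end{document}
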